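\documentclass[a4paper,oneside,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumitem}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[definition]{Remark}

\newcommand{\Zb}{\mathbb{Z}}
\newcommand{\Qb}{\mathbb{Q}}
\newcommand{\Tb}{\mathbb{T}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\xb}{\mathbf{x}}
\newcommand{\Ind}{\mathbf{1}}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\e}{\varepsilon}
\newcommand{\Db}{\bar{\Delta}}
\newcommand\Norm[1]{\left\| #1 \right\|}
\DeclareMathOperator{\row}{row}
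\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\val}{val}

\title[Noncommutative Khintchine inequality for the parabola]{Incidences, interpolation and noncommutative Khintchine inequality for the parabola}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the characters $e^{2\pi i(nx+n^2t)}$, $n\in\Zb$, satisfy the noncommutative Khintchine inequality in $L_p$ for every $p\in[2,6)$, which is the optimal range. For scalar coefficients, this is the periodic Strichartz estimate without loss, asked for by Bourgain and recently obtained by Deng, Fan, Guo, Guo and Luo. We deduce it from an operator-valued inequality of Szemer\'edi--Trotter type: for $2\le p<6$, the $L_p$-norm of a block matrix supported by the incidences between rational points and lines is equivalent to its row and column norm. As applications, we characterize the symmetric spaces in which the Khintchine inequality with the row and column maximum holds for the parabola, and we find a set of integers which is $\Lambda(p)_{cb}$ for all $p<6$ but is not $\Lambda(6)$.
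\end{abstract}

\maketitle

\section{Introduction}

In \cite{Cad21}, Cadilhac determined the symmetric spaces in which the noncommutative Khintchine inequalities hold for Rademacher variables and for free Haar unitaries. The answer is a class of interpolation spaces, fixed by the $L_p$-spaces in which the variables satisfy the inequality. For variables which are neither independent nor free, finding these $L_p$-spaces is the main difficulty. We solve this problem for the characters of the parabola. It leads to two questions, one about thin sets in harmonic analysis and one about matrices with a prescribed support.

\subsection*{Question 1: Khintchine inequalities for sets of characters}

Let $(\M,\tau)$ be a semifinite von Neumann algebra. For a finite sequence $x=(x_n)$ of finitely supported elements of $\M$ and characters $\xi_n$ of a compact abelian group, write
$$Gx=\sum_n x_n\otimes\xi_n,\qquad S_c(x)=\Big(\sum_n x_n^*x_n\Big)^{1/2},\qquad S_r(x)=\Big(\sum_n x_nx_n^*\Big)^{1/2}.$$
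For a symmetric space $E$, the property $Kh_\cap(E,\M)$ of \cite{Cad21} is the equivalence
$$\Norm{Gx}_E\approx\max\big(\Norm{S_c(x)}_E,\Norm{S_r(x)}_E\big).$$
Let $p>2$. When $\M=\mathbb{C}$, the property $Kh_\cap(L_p,\M)$ says that $\{\xi_n\}$ is a $\Lambda(p)$-set. When $\M=\B(\ell^2)$, it says that $\{\xi_n\}$ is a $\Lambda(p)_{cb}$-set in the sense of Harcharras \cite{Har99}.

Bourgain \cite{Bou89} proved that the classes $\Lambda(p)$, $p>2$, are all different. For even $p$, Harcharras constructed $\Lambda(p)_{cb}$-sets which are not $\Lambda(q)$ for any $q>p$. Her examples and those of \cite{BH03} are obtained by expanding an even moment. To our knowledge, the literature contains no $\Lambda(p)_{cb}$-set which fails the inequality at the next even integer.

A natural candidate is the parabola, that is, the system
$$\xi_n(x,t)=e^{2\pi i(nx+n^2t)},\qquad n\in\Zb,\quad (x,t)\in\Tb^2.$$
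It is $\Lambda(4)_{cb}$ by \cite{Har99}. Bourgain \cite{Bou93} showed that it is not $\Lambda(6)$ and asked whether it is $\Lambda(p)$ for $p<6$. After the estimates with a loss obtained in \cite{Bou93}, \cite{BD15}, \cite{GMW24} and \cite{GLY23}, a positive answer was given in 2026 by Deng, Fan, Guo, Guo and Luo \cite{DFGGL26}. See also the work of Li and Yung \cite{LY26} at $p=6$. Our main result gives the same range for operator coefficients.

\begin{theorem}\label{thm:parabola}
Let $2\le p<6$. For every semifinite von Neumann algebra $\M$ and every finite sequence $x$ in $L_p(\M)$,
$$\Big(\int_{\Tb^2}\Big\|\sum_n \xi_n\,x_n\Big\|_p^p\Big)^{1/p}\approx\max\big(\Norm{S_c(x)}_p,\Norm{S_r(x)}_p\big),$$
with constants depending only on $p$.
\end{theorem}

The ranges with scalar and operator coefficients can be very different. The paraboloid $\{(m,n,m^2+n^2)\}$, for instance, is a sum of two infinite sets. The coefficients $x_{m,n}=e_{m,n}$ show that it is not $\Lambda(p)_{cb}$ for any $p>2$.

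Theorem \ref{thm:parabola} has the following two consequences. The first is the counterpart, for the parabola, of the characterizations in \cite{Cad21}.

\begin{theorem}\label{thm:symmetric}
Let $E$ be a quasi-Banach symmetric space on $(0,\infty)$ with the Fatou property, and let $\M=\B(\ell^2)\overline{\otimes}L_\infty(0,1)$. For the parabola, the following are equivalent:
\begin{enumerate}[label=(\roman*)]
\item $Kh_\cap(E,\M)$ holds,
\item $E$ is an interpolation space for $(L_2,L_q)$ for some $q\in(2,6)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:integers}
There is a subset of $\Zb$ which is $\Lambda(p)_{cb}$ for all $p\in(2,6)$ and is not $\Lambda(6)$.
\end{corollary}

\subsection*{Question 2: Matrices supported by incidences}

The analogue of Question 1 for Schatten classes asks which bipartite graphs only support block matrices whose $L_p$-norm is controlled by their rows and columns. For even $p$, it is approached by counting paths and cycles, see \cite{Har99} and \cite{HNO01}. The graph corresponding to the parabola is the incidence graph of points and lines.

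\begin{theorem}\label{thm:incidence}
Let $2\le p<6$. Let $X=(x_{\ell v})$ be a finite matrix with entries in $L_p(\M)$, indexed by lines $\ell$ and points $v$ of the plane $\Qb^2$. Assume that $x_{\ell v}=0$ whenever $v\notin\ell$. Then
$$\Norm{X}_p^p\approx\sum_\ell\tau\Big(\Big(\sum_v x_{\ell v}x_{\ell v}^*\Big)^{p/2}\Big)+\sum_v\tau\Big(\Big(\sum_\ell x_{\ell v}^*x_{\ell v}\Big)^{p/2}\Big),$$
with constants depending only on $p$.
\end{theorem}

Suppose that $n$ points and $n$ lines have a $d$-regular incidence graph. Taking entries equal to $1$ and keeping only the largest singular value gives $d\les n^{2/p}$. Up to the endpoint, this is the Szemer\'edi--Trotter bound $d\les n^{1/3}$ of \cite{ST83}.

We borrow three ideas from the scalar theory. We work over a non-archimedean field, as in \cite{GLY23}. We discard wave packets by means of an $L_2$-estimate on a square function, as in the high-low method of \cite{GMW24}. And, as in \cite{DFGGL26}, we feed a linear estimate into a bilinear one which improves it. The reduction to the bilinear estimate in \cite{DFGGL26} normalizes each arc of the parabola by its mass $\sum|x_n|^2$. This step is not available here: an arc has a row mass and a column mass, and the masses of different arcs do not commute. We replace it with a decomposition by resolvents and an orthogonality property of hexagons.

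In Section \ref{sec:bilinear}, we prove the bilinear estimate. In Section \ref{sec:hexagons}, we study hexagons. In Section \ref{sec:main}, the two are combined to prove Theorem \ref{thm:incidence}. The other statements are deduced in Section \ref{sec:applications}. We do not obtain the weak $L_6$ endpoint known for scalars, and we do not decide whether all the classes $\Lambda(p)_{cb}$ are different.

\section{Preliminaries}

By density, we can assume until Section \ref{sec:applications} that $\tau$ is finite (it is not normalized) and that all operators are bounded. Matrices over $\M$ carry the trace $\mathrm{Tr}\otimes\tau$, still denoted by $\tau$, and $\mu_u(X)$, $u>0$, are the generalized singular values of $X$. Rectangular matrices are seen as corners of square ones. We write $\row(Y_k)$ and $\col(Y_k)$ for the row and the column with entries $Y_k$, and $\e_k$ for independent Rademacher variables.

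Implicit constants may depend on the exponents. They never depend on $(\M,\tau)$ or on the matrices.

\subsection{Martingales}

Our filtrations $(\E_k)_{0\le k\le k_0}$ come from partitions of the indices which get finer as $k$ grows: $\E_kX=\sum_\Gamma\Ind_\Gamma X\Ind_\Gamma$, where $\Gamma$ runs over the $k$-th partition. Set $d_k=\E_{k-1}-\E_k$. We use the following results of \cite{PX97} and \cite{Jun02}.
\begin{itemize}
\item (Burkholder--Gundy) For $2\le s<\infty$, the transforms $T_\e=\sum\e_kd_k$ are uniformly bounded on $L_s$, and $\Norm{\sum d_kX}_s\approx\Norm{\row(d_kX)}_s+\Norm{\col(d_kX)}_s$.
\item (Stein) For $1<s<\infty$, $\Norm{\col(\E_kY_k)}_s\les\Norm{\col(Y_k)}_s$, and similarly for rows.
\item (Doob) For $1\le s<\infty$ and $Y_k\ge0$, $\Norm{\sum\E_kY_k}_s\les\Norm{\sum Y_k}_s$. For $Y\ge0$, there is $a$ such that $\E_kY\le a$ for all $k$ and $\Norm{a}_2\les\Norm{Y}_2$.
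\end{itemize}
If $d_kX\,d_kY$ is fixed by $\E_k$ for all $k$, then $d_k(X\,d_kY)=(\E_kX)\,d_kY$. In that case,
\begin{equation}\label{eq:para}
\sum_k(\E_kX)\,d_kY=\Eb\,T_\e(X\,T_\e Y),
\end{equation}
so this paraproduct satisfies H\"older's inequality whenever the transforms are bounded.

The duality argument in the next lemma is the one used for conditioned square functions in \cite{JX03}.

\begin{lemma}\label{lem:carleson}
Let $U_k=\E_kU_k\ge0$ and $U=\sum U_k$. Assume that $T_k:=\E_k\sum_{j\le k}U_j\le1$ for all $k$. Then $\tau(U^s)\les\tau(U)$ for $1\le s<\infty$.
\end{lemma}

\begin{proof}
We have $\tau(U^2)\le2\sum\tau(U_kT_k)\le2\tau(U)$, which settles the case $s\le2$. Let $s>2$ and let $b$ be conjugate to $2s$. Doob's inequality gives $a\ge\E_kU\ge T_k$ with $\tau(a^2)\les\tau(U)$. Thus $T_k\le T_k^{2/s}\le a^{2/s}$.

By duality and Stein's inequality, $\Norm{U}_s\les|\sum\tau(Y_kU_k^{1/2})|^2$ for some $Y_k=\E_kY_k$ with $\Norm{\col(Y_k)}_b\le1$. Set $S_k=(\sum_{j\ge k}Y_j^*Y_j)^{1/2}$, which we may assume invertible by approximation. By Cauchy--Schwarz,
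$$\Norm{U}_s\les\sum_k\tau\big((S_k^2-S_{k+1}^2)S_k^{b-2}\big)\ \sum_k\tau(U_kS_k^{2-b}).$$
The first sum is at most $\frac2b\tau(S_0^b)$, by concavity of $x\mapsto\tau(x^{b/2})$. The second equals
$$\sum_k\tau\big((S_k^{2-b}-S_{k+1}^{2-b})T_k\big)\le\tau(S_0^{2-b}a^{2/s})\le\tau(a^2)^{1/s}.\qedhere$$
\end{proof}

\subsection{Incidence matrices}

A \emph{line} is a pair $\ell=(y,\eta)\in\Zb^2$, with \emph{slope} $y$. A \emph{point} is a pair $v=(w,\omega)\in\Zb^2$, with \emph{abscissa} $w$. We write $v\in\ell$ if
$$\eta+\omega=yw.$$
After a linear change of coordinates, every finite rational configuration has this form.

An \emph{incidence matrix} is a finite matrix $X$ over $\M$ whose rows are attached to lines, whose columns are attached to points, and whose block $x_{\ell v}$ vanishes unless $v\in\ell$. Several rows may be attached to the same line, and several columns to the same point. Exchanging points and lines, we see that $X^*$ is also an incidence matrix.

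A matrix is \emph{diagonal} if it only connects indices attached to the same point (or to the same line). Let $r(X)$ and $c(X)$ be the diagonal parts of $XX^*$ and $X^*X$. Two distinct lines share at most one point, so
\begin{equation}\label{eq:L4}
\Norm{XX^*-r(X)}_2^2=\sum_v\sum_{\ell\ne\ell'}\Norm{x_{\ell v}x_{\ell'v}^*}_2^2\le\tau(c(X)^2).
\end{equation}

\begin{definition}
The property $RT(q)$ holds if $\Norm{X}_q^q\les\Norm{X}_2^2$ for all incidence matrices such that $r(X)\le1$ and $c(X)\le1$.
\end{definition}

Rescaling $\tau$, it is enough to check it when $\Norm{X}_2=1$. By \eqref{eq:L4}, $RT(4)$ holds. We will show that $RT(q)$ improves itself as long as $q<6$.

\subsection{The $2$-adic tree at a point}\label{sub:tree}

Fix an incidence matrix $X$ with $\Norm{X}_2\le1$. Choose $k_0\ge1$ such that the distinct slopes of its rows are distinct modulo $2^{k_0}$. A \emph{ball} of depth $|I|=k\le k_0$ is a residue class $I$ modulo $2^k$. A ball $I\ne\Zb$ has a parent $I^+$ and a sibling $I'=I^+\setminus I$. Sums involving $I'$ run over $I\ne\Zb$.

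Let $\xb=\bigoplus_v\col_\ell(x_{\ell v})$. This matrix has the same columns as $X$, and each of its rows is attached to an incident pair $(\ell,v)$. Let $X_I=\Ind_IX$ and $\xb_I=\Ind_I\xb$ be obtained by keeping the rows with slope in $I$. For $\kappa\ge0$, define the diagonal matrices
$$g_I=\xb_I^*\xb_I=c(X_I),\qquad\psi_I^\kappa=(1+\kappa g_I)^{-1},\qquad a_I^\kappa=1-\psi_I^\kappa,\qquad\Delta_I^\kappa=\psi_I^\kappa-\psi_{I^+}^\kappa,$$
with $\Delta_\Zb^\kappa=\psi_\Zb^\kappa$. Then $\Delta_I^\kappa\ge0$ and $\sum_{J\supset I}\Delta_J^\kappa=\psi_I^\kappa\le1$. Set
$$U_k^\kappa=\sum_{|I|=k}\xb_I\Delta_I^\kappa\xb_I^*,\qquad U^\kappa=\sum_kU_k^\kappa.$$

\begin{remark}\label{rem:row}
If the $T_I$ are diagonal, then $Y=\row(X_IT_I)$ is an incidence matrix, and $c(Y)$ has the same singular values as $\sum\xb_IT_IT_I^*\xb_I^*$. If moreover $\sum_{I\ni y}T_IT_I^*\le1$ for all $y$, then $r(Y)\le r(X)$.
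\end{remark}

\begin{lemma}\label{lem:vertex}
Let $0<\kappa\le\lambda$. In (1)--(3), we omit the superscript $\kappa$.
\begin{enumerate}
\item $\begin{pmatrix}\Delta_I&\psi_I\psi_{I'}-\psi_{I^+}\\ \psi_{I'}\psi_I-\psi_{I^+}&\Delta_{I'}\end{pmatrix}\ge0$.
\item $\psi_Ia_{I'}\psi_I\le\Delta_I$.
\item $\sum_I\tau(\Delta_I-\psi_Ia_{I'}\psi_I)\le2\sum_I\tau(a_Ia_{I'})\le4\kappa$.
\item $\tau((U^\kappa)^s)\les\kappa^{1-s}$ for $1\le s<\infty$.
\item The diagonal matrix $T_I=T_I^{\kappa,\lambda}:=\sqrt\kappa\,\psi_I^\lambda\psi_{I'}^\kappa\xb_{I'}^*$ satisfies
$$T_IT_I^*\le\Delta_I^\lambda\qquad\text{and}\qquad T_I^*g_IT_I\le\xb_{I'}\Delta_{I'}^\kappa\xb_{I'}^*.$$
Moreover, $T_IT_J^*=0$ if $I\subsetneq J$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $A=\kappa g_I$ and $B=\kappa g_{I'}$, so that $\psi_{I^+}=(1+A+B)^{-1}$.

(1). Given vectors $\zeta,\zeta'$, let $f=\psi_I\zeta$ and $f'=\psi_{I'}\zeta'$. Since $\zeta+\zeta'=(f+f')+Af+Bf'$, Cauchy--Schwarz gives
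\begin{align*}
\langle\zeta+\zeta',\psi_{I^+}(\zeta+\zeta')\rangle&\le\Norm{f+f'}^2+\langle f,Af\rangle+\langle f',Bf'\rangle\\
&=\langle\zeta,\psi_I\zeta\rangle+\langle\zeta',\psi_{I'}\zeta'\rangle+2\,\mathrm{Re}\langle\zeta,\psi_I\psi_{I'}\zeta'\rangle.
\end{align*}

(2). Use the identity $\Delta_I=\psi_IB^{1/2}(1+B^{1/2}\psi_IB^{1/2})^{-1}B^{1/2}\psi_I$ and $\psi_I\le1$.

(3). We have $\tau(a_{I^+})=\tau(\psi_{I^+}(A+B))\le\tau(a_I)+\tau(a_{I'})$, that is, $\tau(\Delta_I)\le\tau(a_{I'})$. As $1-\psi_I^2\le2a_I$, the first inequality follows. By multiplicativity of the Fuglede--Kadison determinant and concavity of $\tau\circ\log$,
\begin{align*}
\tau\log(1+A+B)-\tau\log(1+A)&=\tau\log(1+B-B^{1/2}a_IB^{1/2})\\
&\le\tau\log(1+B)-\tau(a_Ia_{I'}).
\end{align*}
Summing over the tree, $\sum_I\tau(a_Ia_{I'})\le2\sum_{|I|=k_0}\tau\log(1+\kappa g_I)\le2\kappa$.

(4). For the filtration given by slopes modulo $2^k$,
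\begin{equation}\label{eq:tail}
\E_k\sum_{j\le k}U_j^\kappa=\sum_{|I|=k}\xb_I\psi_I^\kappa\xb_I^*\le\kappa^{-1}.
\end{equation}
Since $\tau(U^\kappa)\le1$, Lemma \ref{lem:carleson} applied to $\kappa U^\kappa$ concludes.

(5). Combine (2) with $\kappa g_{I'}(\psi_{I'}^\kappa)^2\le a_{I'}^\lambda$ and $\kappa g_I(\psi_I^\lambda)^2\le a_I^\kappa$. If $I\subsetneq J$, then $I'$ and $J'$ are disjoint.
\end{proof}

\subsection{Sums of $L_p$-spaces}

For $4<p<6$ and $t\ge1$, let $E_t=L_p+tL_4$ and $F_t=L_{p/2}+t^2L_2$. Thus $\Norm{X}_{E_t}=K_t(X,L_p,L_4)$. All constants below are uniform in $t$.

The norm of $E_t$ is equivalent to the Orlicz norm given by $\min(x^p,t^4x^4)$, and similarly for $F_t$. Hence
$$\Norm{X}_{E_t}^2\approx\Norm{XX^*}_{F_t}\qquad\text{and}\qquad\Norm{XY}_{F_t}\les\Norm{X}_{E_t}\Norm{Y}_{E_t}.$$
The Khintchine inequality of \cite{Lus86} extends to $E_t$:
\begin{equation}\label{eq:khE}
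\Big\|\sum\e_kY_k\Big\|_{E_t}\approx\Norm{\row(Y_k)}_{E_t}+\Norm{\col(Y_k)}_{E_t}.
\end{equation}
The lower bound follows by interpolation. For the upper bound, normalize the right side to be $1$. Let $e,f$ be the spectral projections of the row and column square functions on $[0,t^{4/(p-4)}]$. The two square functions of $(eY_kf)$ have $L_p$-norm $\les1$. Those of the other three corners have $L_4$-norm $\les1/t$; for the two mixed corners, use $\Norm{\cdot}_4^2\le\Norm{\cdot}_2\Norm{\cdot}_\infty$.

Martingale transforms are bounded on $E_t$ and $F_t$ by interpolation. So by \eqref{eq:khE}, the Burkholder--Gundy inequality holds in $E_t$.

\section{A bilinear estimate}\label{sec:bilinear}

For $4\le q<6$, set
$$\theta=\frac1{10}\Big(\frac6q-1\Big)\qquad\text{and}\qquad\frac1\beta=\frac2q-\frac\theta2.$$

\begin{proposition}\label{prop:bilinear}
Assume $RT(q)$. Let $A$ and $B$ be incidence matrices with the same rows, such that $r(A),c(A),r(B),c(B)\le1$. Assume that, for some $w_0\in\Zb$ and $m\ge0$, the abscissas of $A$ are congruent to $w_0$ and those of $B$ to $w_0+2^m$, modulo $2^{m+1}$. Then
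$$\Norm{A^*B}_s^s\les\Norm{A}_2^2+\Norm{B}_2^2,\qquad1\le s\le\beta.$$
\end{proposition}

Note that H\"older's inequality only reaches $s=q/2$. In this section, we rescale $\tau$ so that $\Norm{A}_2^2+\Norm{B}_2^2=1$. We fix $n\ge1$ and a power of two $N\ge2$. We write $x\lea y$ if $x\les_\delta(nN)^\delta y$ for all $\delta>0$.

\subsection{Cells and packets}

A \emph{cell} of generation $k$ is the set of lines $(y,\eta)$ with prescribed values of $y$ modulo $2^k$ and of $\eta-w_0y$ modulo $2^{m+k}$. In this section, $(\E_k)$ is the filtration given by cells.

A line through $v=(w_0+2^mi,\omega)$ satisfies $\eta-w_0y=2^miy-\omega$. So the lines through $v$ with slope in a ball $I$ lie in a single cell $\Gamma(v,I)$, of generation $|I|$. As $i$ is even for the points of $A$ and odd for those of $B$, the same formula gives two facts.
\begin{itemize}
\item[G1.] If $v$ is a point of $A$ and $v'$ is a point of $B$, the balls $I$ such that $\Gamma(v,I)=\Gamma(v',I)$ form a chain.
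\item[G2.] There is an involution $\Gamma\mapsto\Gamma'$ on the cells of generation $k\ge1$, which preserves the parent cell and has no fixed point, such that $\Gamma(v,I)'=\Gamma(v,I')$ for all points $v$ of $A$. There is another one for $B$.
\end{itemize}

We use the notation of Subsection \ref{sub:tree} for $X=A$. All the definitions below have an analogue for $B$. Set $\Db_I=\Delta_I^N$ if $|I|<k_0$ and $\Db_I=\Delta_I^N+a_I^N$ if $|I|=k_0$, so that $\sum_{I\ni y}\Db_I=1$ for all $y$.

A \emph{packet family} for $A$ is a family $Z=(Z_I)$ of matrices with the same rows and columns as $A$, such that the block $(\ell,v)$ of $Z_I$ vanishes unless $\ell\in\Gamma(v,I)$. Write
$$Z^{[k]}=\sum_{|I|=k}Z_I\Db_I^{1/2},\qquad\Sigma Z=\sum_kZ^{[k]},\qquad S_k(Z)=\sum_{|I|=k}Z_IZ_I^*,\qquad S(Z)=\sum_kS_k(Z).$$
The partial sums $Z^{[\le k]}$, $Z^{[<k]}$ and $Z^{[\ge k]}$ have the obvious meaning. Observe that $S_k(Z)$ is fixed by $\E_k$. The family $A^\flat=(A_I\Db_I^{1/2})$ is a packet family, and $\Sigma A^\flat=A$.

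\begin{lemma}\label{lem:orth}
Let $Z$ be a packet family for $A$.
\begin{enumerate}
\item $\E_k(Z^{[\le k]}Z^{[\le k]*})\le\E_kS(Z)$, and the same holds for $Z^{[<k]}$. In particular, $\Norm{\Sigma Z}_2^2\le\tau(S(Z))$.
\item Let $F_k$ have the same rows and columns as $B$. Assume that its block $(\ell,v')$ vanishes unless $\ell\in\Gamma(v',I)$ for some $I$ of depth $k$. Then
$$\Big\|\sum_kZ^{[k]*}F_k\Big\|_2^2\le\sum_k\tau(S_k(Z)F_kF_k^*).$$
\end{enumerate}
\end{lemma}

\begin{proof}
(1). If the slopes of a cell $\Gamma$ of generation $k$ form the ball $I$, then $\Ind_\Gamma Z^{[\le k]}=\sum_{J\supset I}\Ind_\Gamma Z_J\Db_J^{1/2}$. Apply Cauchy--Schwarz.

(2). The block $(v,v')$ of the sum is $\sum_I(\Db_I^{1/2})_{vv}(Z_I^*F_{|I|})_{vv'}$. By G1, the nonzero terms are indexed by a chain, along which $\sum\Db_I\le1$. So the squared $L_2$-norm of this block is at most $\sum_I\|(Z_I^*F_{|I|})_{vv'}\|_2^2$. Sum over $v$ and $v'$.
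\end{proof}

\subsection{Removing the large packets}

Let $S=S(A^\flat)$. Its diagonal part is $r(A)\le1$. Its off-diagonal part is that of $\sum A_I\Delta_I^NA_I^*$. By \eqref{eq:L4}, Remark \ref{rem:row} and Lemma \ref{lem:vertex}(4),
\begin{equation}\label{eq:excess}
\Norm{(S(A^\flat)-1)_+}_2^2\les1/N.
\end{equation}

\begin{lemma}\label{lem:split}
There are packet families $Z,Z'$ with $A^\flat=Z+Z'$, and a diagonal projection $P$ with $\tau(1-P)\les1/n$, such that for $2\le s<\infty$,
$$\Norm{S(Z)}_s\lea1,\qquad\tau(S(Z'))+\tau(S(Z')^2)\lea1/N,\qquad\Norm{(\Sigma Z)P}_s\lea N^{1/s}\sqrt{nN}.$$
\end{lemma}

\begin{proof}
\emph{Step 1: a decomposition of $\Db_I$.} Set $\pi_\Zb=\Db_\Zb$, and $\pi_I=\Db_I-\psi_I^Na_{I'}^N\psi_I^N$ for the other balls. By Lemma \ref{lem:vertex}, $0\le\pi_I\le\Db_I$, and the diagonal matrix
$$\Lambda=\sum_{I\ne\Zb}(\pi_I+a_I^Na_{I'}^Na_I^N)$$
has trace $\les N$. We take $P=\Ind_{[0,nN]}(\Lambda)$.

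Let $\kappa$ run over $\{1,2,4,\dots,N\}$. Set $\kappa'=\kappa/2$ if $\kappa>1$, and $\kappa'=0$ if $\kappa=1$. The resolvent identity gives $a_{I'}^N=\sum_\kappa(\kappa-\kappa')\psi_{I'}^\kappa g_{I'}\psi_{I'}^{\kappa'}$. Hence, for $I\ne\Zb$,
\begin{equation}\label{eq:Db}
\Db_I=\pi_I+\sum_\kappa T_I^{\kappa,N}R_I^\kappa\psi_I^N,\qquad\text{where }R_I^\kappa=\frac{\kappa-\kappa'}{\sqrt\kappa}\,\xb_{I'}\psi_{I'}^{\kappa'}.
\end{equation}
Since $g_{I'}\le1$, we have $R_I^{\kappa*}R_I^\kappa\le2a_{I'}^N$. By Lemma \ref{lem:vertex}(2), we can write $\pi_I^{1/2}=\alpha_I\Db_I^{1/2}$ and $R_I^\kappa\psi_I^N=\alpha_I^\kappa\Db_I^{1/2}$. Here $\alpha_I$ and $\alpha_I^\kappa=\Ind_{I'}\alpha_I^\kappa$ are diagonal, have norm at most $\sqrt2$, and vanish on $\ker\Db_I$. Put $Y_k^\kappa=\sum_{|I|=k}A_IT_I^{\kappa,N}$ for $k\ge1$. Then \eqref{eq:Db} yields
\begin{equation}\label{eq:Aflat}
A_I^\flat=(A_I\pi_I^{1/2})\alpha_I+\sum_\kappa Y_{|I|}^\kappa\alpha_I^\kappa,
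\end{equation}
where the sum over $\kappa$ is absent for $I=\Zb$.

\emph{Step 2: truncation.} By Lemma \ref{lem:vertex}(5), $\sum_kY_k^\kappa Y_k^{\kappa*}\le S$. The same lemma shows that the incidence matrix $\col_k(Y_k^\kappa)$ satisfies $r\le1$ and $c\le U^\kappa$. So by \eqref{eq:L4}, the matrix $G^\kappa=\sum_kY_k^{\kappa*}Y_k^\kappa$ satisfies $\Norm{(G^\kappa-1)_+}_2^2\les1/\kappa$. Let
$$e=\Ind_{[0,2]}(S)\qquad\text{and}\qquad f^\kappa=\Ind_{[0,2N/\kappa]}(G^\kappa).$$
Together with \eqref{eq:excess}, we get
\begin{equation}\label{eq:small}
\tau((1-e)S^2)\les1/N\qquad\text{and}\qquad\tau((1-f^\kappa)G^\kappa)\les1/N.
\end{equation}

Multiplying by these projections destroys the support conditions, which we restore as follows. Let $\Pi_I$ keep the blocks $(\ell,v)$ with $\ell\in\Gamma(v,I)$. Let $\Pi_kY=\sum_\Gamma\Ind_\Gamma Y\Ind_{\Gamma'}$, where $\Gamma$ runs over the cells of generation $k$. The range of $\Pi_k$ is contained in that of $d_k$, and $\Pi_kY_k^\kappa=Y_k^\kappa$ by G2. Moreover,
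\begin{equation}\label{eq:Pi}
\begin{gathered}
(\Pi_IY)(\Pi_IY)^*\le\E_{|I|}(YY^*),\\
(\Pi_kY)(\Pi_kY)^*\le\E_k(YY^*),\qquad(\Pi_kY)^*(\Pi_kY)\le\E_k(Y^*Y).
\end{gathered}
\end{equation}
Define
$$\tilde A_I=\Pi_I(eA_I\pi_I^{1/2}),\qquad\tilde Y_k^\kappa=\Pi_k(eY_k^\kappa f^\kappa),\qquad Z_I=\tilde A_I\alpha_I+\sum_\kappa\tilde Y_{|I|}^\kappa\alpha_I^\kappa.$$
By G2, $Z$ is a packet family. By \eqref{eq:Pi} and Doob's inequality, for $2\le s<\infty$,
\begin{equation}\label{eq:good}
\|\row(\tilde A_I)\|_s\les1,\qquad\|\row_k(\tilde Y_k^\kappa)\|_s\les1,\qquad\|\col_k(\tilde Y_k^\kappa)\|_s\les\sqrt{N/\kappa}.
\end{equation}
There are $O(\log N)$ values of $\kappa$, so the bound on $S(Z)$ follows.

By \eqref{eq:Aflat}, $Z'=A^\flat-Z$ is built in the same way from the families $((1-e)A_I\pi_I^{1/2})_I$, $((1-e)Y_k^\kappa)_k$ and $(eY_k^\kappa(1-f^\kappa))_k$. The squared row square functions of the first two are at most $(1-e)S$. That of the third is at most $2$ and has trace $\les1/N$. The bounds on $S(Z')$ follow from \eqref{eq:small}, \eqref{eq:Pi} and Doob's inequality.

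\emph{Step 3: the bound on $\Sigma Z$.} Since $\psi_I^N=1-a_I^N$,
$$\Sigma Z=\sum_I\tilde A_I\pi_I^{1/2}-\sum_{\kappa,I}(\tilde Y_{|I|}^\kappa\Ind_{I'})(R_I^\kappa a_I^N)+\sum_{\kappa,I}\tilde Y_{|I|}^\kappa R_I^\kappa.$$
The first sum, and the second for fixed $\kappa$, is the product of a row controlled by \eqref{eq:good} and of a column whose squared modulus is at most $1+2\Lambda$. After multiplication by $P$, their $L_s$-norms are $\les\sqrt{nN}$.

For fixed $\kappa$, the third sum equals $\frac{\kappa-\kappa'}{\sqrt\kappa}\big(\sum_k\tilde Y_k^\kappa\Psi_k\big)\xb$, where, by \eqref{eq:tail},
$$\Psi_k=1-\kappa'\sum_{|I|=k}\xb_I\psi_I^{\kappa'}\xb_I^*=1-\kappa'\E_kU^{\kappa'}+\kappa'\sum_{j>k}U_j^{\kappa'}.$$
(On matrices which are diagonal with respect to the points of $A$, cells and slopes give the same filtration.) Let $\tilde Y=\sum_k\tilde Y_k^\kappa$. By Burkholder--Gundy and \eqref{eq:good}, $\|\tilde Y\|_s\les\sqrt{N/\kappa}$ for all $s\ge2$. Now
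$$\sum_k\tilde Y_k^\kappa\Psi_k=\tilde Y-\kappa'\sum_k(d_k\tilde Y)\,\E_kU^{\kappa'}+\kappa'\sum_{j\ge1}(\tilde Y-\E_{j-1}\tilde Y)U_j^{\kappa'}.$$
Both $d_k\tilde Y$ and $d_kU^{\kappa'}$ lie in the range of $\Pi_k$, so their product is fixed by $\E_k$. The adjoint of \eqref{eq:para} therefore applies to the middle sum. For the last sum, write
$$\sum_j(\E_{j-1}\tilde Y)U_j^{\kappa'}=\row\big(\E_{j-1}(\tilde Y(U_j^{\kappa'})^{1/2})\big)\col\big((U_j^{\kappa'})^{1/2}\big)$$
and use Stein's inequality. With Lemma \ref{lem:vertex}(4), we obtain
$$\Big\|\sum_k\tilde Y_k^\kappa\Psi_k\Big\|_s\les\|\tilde Y\|_s+\|\tilde Y\|_{2s}\|\kappa'U^{\kappa'}\|_{2s}\les N^{1/s}\sqrt{N/\kappa}.$$
Since $\Norm{\xb}_\infty\le1$, summing over $\kappa$ concludes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bilinear}]
Apply Lemma \ref{lem:split} to $A$ and to $B$. Write $W_A=\Sigma Z_A$ and $V_A=\Sigma Z_A'$, so that $A=W_A+V_A$, and likewise for $B$. We claim that
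\begin{equation}\label{eq:VV}
\Norm{P_AV_A^*V_BP_B}_2^2\lea1/N.
\end{equation}
Split $V_A^*V_B=\sum_{k,j}(Z_A')^{[k]*}(Z_B')^{[j]}$ according to whether $j\le k$ or $j>k$. The two parts are treated in the same way. Since $Z_B'=B^\flat-Z_B$, the first is
$$\sum_k(Z_A')^{[k]*}(B^\flat)^{[\le k]}-\sum_j(Z_A')^{[\ge j]*}Z_B^{[j]}.$$
The matrix $(B^\flat)^{[\le k]}$ is an incidence matrix, so Lemma \ref{lem:orth} applies to the first sum. By \eqref{eq:excess}, its squared $L_2$-norm is at most
$$\tau(S(Z_A')S(B^\flat))\le\tau(S(Z_A'))+\Norm{S(Z_A')}_2\|(S(B^\flat)-1)_+\|_2\lea1/N.$$
Multiply the second sum by $P_A$ on the left and apply Lemma \ref{lem:orth} with the roles of $A$ and $B$ exchanged, and with $F_j=(Z_A')^{[\ge j]}P_A=(V_A-(Z_A')^{[<j]})P_A$. Its squared $L_2$-norm is at most $2\tau(S(Z_B)\Omega)$, where $\Omega=V_AP_AV_A^*+S(Z_A')$.

We have $\Norm{\Omega}_1\lea1/N$. Also $\Norm{\Omega}_2\les(nN)^2$, because $\Norm{V_AP_A}_4\le\Norm{A}_4+\Norm{W_AP_A}_4$. Hence, for $s\ge2$,
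$$\tau(S(Z_B)\Omega)\le\Norm{S(Z_B)}_s\Norm{\Omega}_1^{1-2/s}\Norm{\Omega}_2^{2/s}\lea(nN)^{6/s}/N.$$
Taking $s$ large proves \eqref{eq:VV}.

By $RT(q)$, $\Norm{A}_q\les1$ and $\Norm{A(1-P_A)}_q\les n^{-1/q}$, and the same holds for $B$. We also have
$$P_AA^*BP_B=P_A(W_A^*B+A^*W_B-W_A^*W_B+V_A^*V_B)P_B.$$
For $0<u\le1$, choose $n=u^{-q\theta}$ and $N\approx u^{4/q-1-2\theta}$, so that $nN\les u^{-2/q+2\theta}$. Using Lemma \ref{lem:split} with $s$ large, we find for every $\delta>0$ that
$$\mu_{6u}(A^*B)\les n^{-1/q}u^{-2/q}+u^{-\delta}\big(\sqrt{nN}\,u^{-1/q}+nN+(Nu)^{-1/2}\big)\les u^{-2/q+\theta-\delta}.$$
Since $\Norm{A^*B}_1\le1$, the proposition follows.
\end{proof}

\section{Hexagons and labelled matrices}\label{sec:hexagons}

An incidence matrix $Z$ is \emph{labelled} if each column carries an integer $\tilde y$ and each row carries an integer $\tilde w$, in such a way that $y\ne\tilde y$ and $w\ne\tilde w$ at every nonzero entry. Let $\val$ be the $2$-adic valuation. Denote by $Z_{ij}$ the part of $Z$ where $\val(y-\tilde y)=i$ and $\val(w-\tilde w)=j$. Set
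$$Z_{i\bullet}=\sum_jZ_{ij},\qquad Z_{\bullet j}=\sum_iZ_{ij},\qquad Z^c=\row_i(Z_{i\bullet}),\qquad Z^r=\col_j(Z_{\bullet j}).$$
Thus $Z^c$ is obtained by cutting the columns of $Z$ into pieces, and $Z^r$ by cutting its rows. Both are incidence matrices.

\begin{proposition}\label{prop:hexagon}
Let $4<p<6$ and $t\ge1$. For every labelled incidence matrix $Z$,
$$\Norm{Z}_{E_t}\les\Norm{Z^c}_{E_t}+\Norm{Z^r}_{E_t}.$$
\end{proposition}

To interpolate, we first enlarge the incidence relation. Let $\Pc_{ij}$ be the projection which keeps the entries such that
$$\val(y-\tilde y)=i,\qquad\val(w-\tilde w)=j,\qquad\eta+\omega\equiv yw\pmod{2^{i+j+1}}.$$
Consider random block matrices $f=(f_{ij})$, where each $f_{ij}$ has the same rows and columns as $Z$, and set $\Phi(f)=\big(\Pc_{ij}\Eb(\e_{ij}f_{ij})\big)_{i,j}$.

\begin{lemma}\label{lem:hexagon}
The map $\Phi$ is bounded from $L_s$ to $L_s$ for $2\le s\le6$.
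\end{lemma}

\begin{proof}
It is a contraction for $s=2$, so it suffices to treat $s=6$. Let $Y_{ij}=\Eb(\e_{ij}f_{ij})$ and $M_m=\sum_{i+j=m}e_{ij}\otimes\Pc_{ij}Y_{ij}$. We claim that
\begin{equation}\label{eq:6orth}
\tau(M_{m_1}^*M_{m_2}M_{m_3}^*M_{m_4}M_{m_5}^*M_{m_6})=0\quad\text{if }m_1,\dots,m_6\text{ are distinct.}
\end{equation}
A nonzero term in this trace comes from a hexagon. It has three rows, with slopes $y_1,y_2,y_3$ and block indices $i_1,i_2,i_3$. It has three columns, with abscissas $w_{12},w_{13},w_{23}$ and block indices $j_{12},j_{13},j_{23}$, the column $ab$ being adjacent to the rows $a$ and $b$.

The six sums $i+j$ along the edges are distinct. So the three $i$ are distinct, say $i_1<i_2<i_3$, and so are the three $j$. Comparing with the label of the common neighbour, we get
$$\val(y_a-y_b)=\min(i_a,i_b),\qquad\val(w_{ab}-w_{ac})=\min(j_{ab},j_{ac}).$$
Let $m$ be the least of the six sums. The alternating sum of the six congruences gives
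$$(y_1-y_2)(w_{12}-w_{13})+(y_2-y_3)(w_{23}-w_{13})\equiv0\pmod{2^{m+1}}.$$
The two terms have valuations $i_1+\min(j_{12},j_{13})$ and $i_2+\min(j_{23},j_{13})$. But $m$ is the least of the distinct numbers $i_1+j_{12}$, $i_1+j_{13}$ and $i_2+j_{23}$, and $i_2+j_{13}>m$. So exactly one term has valuation $m$, and the other has a larger valuation. This contradiction proves \eqref{eq:6orth}.

By Pisier's inequality for $p$-orthogonal sums \cite{Pis00}, condition \eqref{eq:6orth} implies
$$\Norm{\Phi(f)}_6\les\Norm{\row(M_m)}_6+\Norm{\col(M_m)}_6.$$
By symmetry, it remains to bound the row norm. For fixed $i$ and $j$, say that two rows $(y,\eta,\tilde w)$ and $(y',\eta',\tilde w')$ are equivalent if
$$y\equiv y'\ (\mathrm{mod}\ 2^{i+1}),\qquad\tilde w\equiv\tilde w'\ (\mathrm{mod}\ 2^{j+1}),\qquad\eta-\eta'\equiv(y-y')\tilde w\ (\mathrm{mod}\ 2^{i+j+1}).$$
For the relation defining $\Pc_{ij}$, equivalent rows have the same neighbours, and rows with a common neighbour are equivalent. So if $\E_{ij}$ is the expectation given by this partition,
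$$(\Pc_{ij}Y)(\Pc_{ij}Y)^*\le\E_{ij}(YY^*).$$
For fixed $i$, the partitions get finer as $j$ grows. By Doob's and Bessel's inequalities,
$$\Big\|\sum_mM_mM_m^*\Big\|_3\le\Big\|\bigoplus_i\sum_j\E_{ij}(Y_{ij}Y_{ij}^*)\Big\|_3\les\Big\|\bigoplus_i\sum_jY_{ij}Y_{ij}^*\Big\|_3\le\Norm{f}_6^2.\qedhere$$
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:hexagon}]
All norms are in $E_t$. The decomposition in $i$ is a martingale difference decomposition, for the partitions given by $y$ and $\tilde y$ modulo $2^k$. The same holds in $j$. Let $M=(Z_{ij})_{i,j}$. Using Burkholder--Gundy in $i$, then in $j$, and then in $i$ again,
\begin{align*}
\Norm{Z}&\les\Norm{Z^c}+\Norm{\col_i(Z_{i\bullet})}\\
&\les\Norm{Z^c}+\Norm{\col_{i,j}(Z_{ij})}+\Norm{M}\les\Norm{Z^c}+\Norm{Z^r}+\Norm{M}.
\end{align*}
Since $M=\Phi((\e_{ij}Z_{ij})_{i,j})$, Lemma \ref{lem:hexagon}, \eqref{eq:khE} and Burkholder--Gundy give
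$$\Norm{M}\les\Big\|\bigoplus_i\row_j(Z_{ij})\Big\|+\Big\|\bigoplus_j\col_i(Z_{ij})\Big\|\les\Big\|\bigoplus_iZ_{i\bullet}\Big\|+\Big\|\bigoplus_jZ_{\bullet j}\Big\|.$$
Passing from a row or a column to the direct sum of its entries is a contraction on $L_2$ and on $L_\infty$, hence on $E_t$. So the right side is at most $\Norm{Z^c}+\Norm{Z^r}$.
\end{proof}

\section{Incidence matrices in $L_p$ for $p<6$}\label{sec:main}

In this section, we assume $RT(q)$ for some $q\in[4,6)$, and we define $p=p(q)\in(q,6)$ by
$$\frac4p=\frac4q-\frac\theta5.$$

\begin{proposition}\label{prop:improve}
$RT(q)$ implies $RT(s)$ for all $s\in[2,p)$.
\end{proposition}

Let $0<\rho,\gamma\le1$. We say that an incidence matrix $X$ is \emph{$(\rho,\gamma)$-tame} if $\Norm{X}_2\le1$ and, for all $s\ge1$,
$$\tau(r(X)^s)\les_s\rho^{s-1}\qquad\text{and}\qquad\tau(c(X)^s)\les_s\gamma^{s-1}.$$
Throughout, these constants depend only on $s$.

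\begin{remark}\label{rem:tame}
Let $X$ be $(\rho,\gamma)$-tame. Let $e_0=\Ind_{[0,\rho]}(r(X))$ and $e_i=\Ind_{(2^{i-1}\rho,2^i\rho]}(r(X))$, and define $f_j$ in the same way from $c(X)$ and $\gamma$. Put $k=\max(i,j)$ and $X_{ij}=2^{-k/2}e_iXf_j$. Then $r(X_{ij})\le\rho$, $c(X_{ij})\le\gamma$ and $\Norm{X_{ij}}_2^2\les_s2^{-ks}$ for all $s$. In particular, $RT(q)$ gives $\Norm{X}_q\les1$.
\end{remark}

\subsection{The bilinear terms}

\begin{lemma}\label{lem:branching}
Let $X$ be $(1,1)$-tame, with $c(X)\le1$. Let $M_I=M_{I'}^*$ be diagonal contractions such that $W=\row(X_IM_I)$ is $(1,1)$-tame. Then $H=\sum_IX_IM_IX_{I'}^*$ satisfies $\Norm{H}_{p/2}\les1$.
\end{lemma}

\begin{proof}
As in \eqref{eq:L4}, $\Norm{H}_2^2=\sum\tau(M_I^*g_IM_Ig_{I'})\le\Norm{W}_2^2\le1$. The only other fact about $W$ that we use is $\Norm{W}_q\les1$.

Assume first that $r(X)\le1$. We show that $\Norm{H}_{p_1/2}\les1$, where $4/p_1=4/q-\theta/4$. Let $H_I=X_IM_IX_{I'}^*$. For the filtration given by slopes, $d_kH=\sum_{|I|=k}H_I$ is self-adjoint, and $\sum_k(d_kH)^2=\sum_IH_IH_I^*=:Q$. By Burkholder--Gundy, and since $\tau(Q)\le1$, it is enough to prove that
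\begin{equation}\label{eq:Q}
\mu_{3u}(Q)\les u^{-4/q+\theta/3}\log(2/u),\qquad0<u\le1.
\end{equation}

For $j\ge0$, let $f_{Ij}=\Ind_{(2^{-j-1},2^{-j}]}(|M_I|)$ and
$$A_{Ij}=2^jX_IM_If_{Ij},\qquad B_{Ij}=X_{I'}f_{Ij},\qquad H_{Ij}=A_{Ij}B_{Ij}^*.$$
Set $m_{Ij}=\Norm{A_{Ij}}_2^2+\Norm{B_{Ij}}_2^2$. Then
$$H_I=\sum_j2^{-j}H_{Ij},\qquad\sum_{I,j}4^{-j}A_{Ij}A_{Ij}^*=WW^*,\qquad\sum_{I,j}4^{-j}m_{Ij}\le5,$$
where the last bound uses $M_I^*=M_{I'}$. Proposition \ref{prop:bilinear}, applied to $A_{Ij}^*$ and $B_{Ij}^*$, gives $\Norm{H_{Ij}}_s^s\les m_{Ij}$ for $1\le s\le\beta$.

Recall that $\beta>2$, and let $\beta'$ be its conjugate. For $j<k$,
$$2^{-j-k}\Norm{H_{Ij}H_{Ik}^*}_1\les2^{-(k-j)(1-2/\beta)}(4^{-j}m_{Ij})^{1/\beta'}(4^{-k}m_{Ik})^{1/\beta}.$$
So for a suitable $C$, the terms of $Q=\sum2^{-j-k}H_{Ij}H_{Ik}^*$ with $|j-k|\ge C\log(2/u)$ have total $L_1$-norm at most $u$. The sum of the other terms is at most $O(\log(2/u))\,Q'$, where $Q'=\sum4^{-j}H_{Ij}H_{Ij}^*$.

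Let $h^{-q}=u^{1-\theta}$ and $e_{Ij}=\Ind_{(h^2,\infty)}(B_{Ij}B_{Ij}^*)$. By $RT(q)$, $\tau(e_{Ij})\les h^{-q}m_{Ij}$. Hence
$$\Norm{H_{Ij}e_{Ij}}_2^2\le\Norm{H_{Ij}}_\beta^2\,\tau(e_{Ij})^{1-2/\beta}\les u^{(1-\theta)(1-2/\beta)}m_{Ij}.$$
Also, $H_{Ij}(1-e_{Ij})H_{Ij}^*\le h^2A_{Ij}A_{Ij}^*$. It follows that
$$\mu_{2u}(Q')\les h^2u^{-2/q}+u^{-1+(1-\theta)(1-2/\beta)}=u^{-4/q+2\theta/q}+u^{-4/q+\theta(4/q-\theta)}.$$
Since $q<6$ and $\theta\le1/20$, this proves \eqref{eq:Q}.

In the general case, let $\delta>0$ and $e=\Ind_{[0,u^{-\delta}]}(r(X))$. By tameness, $\tau(1-e)\les_\delta u$, so the support of $H-eHe$ has trace $\les u$. The first case applies to $u^{\delta/2}eX$ and gives $\Norm{eHe}_{p_1/2}\les u^{-\delta}$. Thus $\mu_{Cu}(H)\les u^{-2/p_1-\delta}$ for $u\le1$. As $p<p_1$, a small $\delta$ concludes.
\end{proof}

\subsection{Cutting the columns}

The next lemma has two thresholds $K\le K'$. What matters is that $K'$ only appears in the additive constant.

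\begin{lemma}\label{lem:cut}
Let $X$ be $(\rho,\gamma)$-tame, with $c(X)\le\gamma$. Let $1\le K\le K'$, $\kappa=K/\gamma$ and $\lambda=K'/\gamma$. Define the incidence matrices
$$Y=\row\big(X_I(\Delta_I^\kappa)^{1/2}\big),\qquad L=\sum_IX_IT_I^{\kappa,\lambda},\qquad L^c=\row_k\Big(\sum_{|I|=k}X_IT_I^{\kappa,\lambda}\Big).$$
Then:
\begin{enumerate}
\item each block of $L$ is the corresponding block of $X$ multiplied on the right by a contraction, so that $r(L)\le r(X)$;
\item $Y$ is $(\rho,\gamma/K)$-tame, $L$ is $(\rho,\gamma)$-tame and $L^c$ is $(\rho,\gamma/K')$-tame;
\item $\Norm{X}_{E_t}\les\Norm{Y}_{E_t}+\sqrt K\Norm{L}_{E_t}+C(K')$.
\end{enumerate}
The implicit constants do not depend on $K$, $K'$, $\rho$, $\gamma$ or $t$.
\end{lemma}

A column of $L$ is attached to an incident pair, and we label it by the slope $\tilde y$ of that pair. Then $L^c$ is obtained from $L$ as in Section \ref{sec:hexagons}.

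\begin{proof}
Write $T_I=T_I^{\kappa,\lambda}$. All martingales are relative to the filtration given by slopes.

(1). By Lemma \ref{lem:vertex}(5), $\sum_{I\ni y}T_I$ is a contraction for every $y$.

(2). For $Y$ and $L^c$, combine Remark \ref{rem:row} with Lemma \ref{lem:vertex}(4) and (5). For $L$, note that $c(L)=|\sum\xb_IT_I|^2$. This sum is a martingale whose squared row and column square functions are at most $U^\lambda$ and $U^\kappa$. Conclude by Burkholder--Gundy.

(3). Distinct lines with the same slope do not meet, so $XX^*=r(X)+\sum_IX_IX_{I'}^*$. Insert the identity
$$1=\psi_I^\kappa\psi_{I'}^\kappa+\psi_I^\lambda a_{I'}^\kappa+a_I^\kappa\psi_{I'}^\lambda+M_I,\qquad M_I:=a_I^\kappa a_{I'}^\lambda+a_I^\lambda a_{I'}^\kappa-a_I^\kappa a_{I'}^\kappa,$$
between $X_I$ and $X_{I'}^*$. This gives, term by term,
$$XX^*=r(X)+D_0+D_1+D_1^*+H.$$
By tameness, $\Norm{r(X)}_{p/2}\les1$.

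\emph{The term $D_0$.} By Lemma \ref{lem:vertex}(1), $D_0\le\sum X_I\psi_{I^+}^\kappa X_{I'}^*+YY^*$. Moreover,
$$YY^*=\sum_IX_I\psi_{I^+}^\kappa X_{I'}^*+\sum_{|I|=k_0}X_I\psi_I^\kappa X_I^*.$$
Hence $D_0\le2YY^*$.

\emph{The term $D_1$.} Let $R=\sqrt\kappa\,X\xb^*$, so that $\Norm{R}_{E_t}\le\sqrt K\Norm{X}_{E_t}$. Since $a_{I'}^\kappa=\kappa\psi_{I'}^\kappa\xb_{I'}^*\xb_{I'}$, we have $D_1^*=\sum_k(\E_kR)\,d_k(L^*)$. Each ball has two children, so $d_kR\,d_k(L^*)$ is fixed by $\E_k$. By \eqref{eq:para},
$$\Norm{D_1}_{F_t}\les\sqrt K\Norm{X}_{E_t}\Norm{L}_{E_t}.$$

\emph{The term $H$.} For $\alpha,\alpha'\in\{\kappa,\lambda\}$, we have $(a_{I'}^{\alpha'})^2\le K'a_{I'}^\alpha$. By Lemma \ref{lem:vertex}(2), $a_I^\alpha a_{I'}^\alpha a_I^\alpha\le2a_{I'}^\alpha+2\Delta_I^\alpha$. Therefore
$$M_IM_I^*\les K'(\lambda g_{I'}+\Delta_I^\kappa+\Delta_I^\lambda).$$
We have $\sum_{I\ni y}\lambda g_{I'}\le K'$. Furthermore, $\sum\xb_Ig_{I'}\xb_I^*=\sum_k(d_k(\xb\xb^*))^2$, and by Burkholder--Gundy its $L_s$-norm is $\les\gamma^{2-1/s}$. By Remark \ref{rem:row}, the matrices $M_I/C(K')$ satisfy the assumptions of Lemma \ref{lem:branching} for a suitable $C(K')$. Thus $\Norm{H}_{p/2}\les C(K')$.

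Altogether,
$$\Norm{X}_{E_t}^2\les\Norm{Y}_{E_t}^2+\sqrt K\Norm{X}_{E_t}\Norm{L}_{E_t}+C(K'),$$
which implies (3).
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Proposition \ref{prop:improve}]
Fix $\delta>0$ and $t\ge1$, and set $\Theta(x)=\max(1,t^8x)^\delta$. Let $\mathcal K$ be the best constant such that
$$\Norm{X}_{E_t}\le\mathcal K\,\Theta(\rho\gamma)$$
for all $(\M,\tau)$ and all incidence matrices with $\Norm{X}_2\le1$, $r(X)\le\rho\le1$ and $c(X)\le\gamma\le1$. For such a matrix, \eqref{eq:L4} applied to $X$ or to $X^*$ gives
\begin{equation}\label{eq:trivial}
\Norm{X}_{E_t}^2\les1+t^2\min(\rho,\gamma)^{1/2}\le1+(t^8\rho\gamma)^{1/4}.
\end{equation}
So $\mathcal K$ is finite. We will show that it is bounded independently of $t$.

Rescaling $\tau$ shows that the defining inequality holds with an extra factor $\Norm{X}_2^{2/p}$. By Remark \ref{rem:tame}, it follows that
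\begin{equation}\label{eq:tame}
\Norm{X}_{E_t}\les\mathcal K\,\Theta(\rho\gamma)\quad\text{for every $(\rho,\gamma)$-tame }X.
\end{equation}

Let $1\le K_1\le K_2\le K_3$ be constants to be chosen, and let $X$ be as in the definition of $\mathcal K$. If $t^8\rho\gamma\le K_3$, then $\Norm{X}_{E_t}\le C(K_3)$ by \eqref{eq:trivial}. We may therefore assume that $\Theta(\rho\gamma/K)=K^{-\delta}\Theta(\rho\gamma)$ for $1\le K\le K_3$.

Apply Lemma \ref{lem:cut} to $X$ with thresholds $(K_1,K_3)$, to obtain $Y$ and $L$. Since $c(L^*)=r(L)\le\rho$, we can apply it again to $L^*$ with thresholds $(K_2,K_3)$, to obtain $Y'$ and $L'$.

The matrix $Z=L'^*$ is a labelled incidence matrix, and $Z^r=(L'^c)^*$ is $(\rho/K_3,\gamma)$-tame. The blocks of $Z$ are those of $L$ multiplied on the left by contractions. So $c(Z^c)\le c(L^c)$, while $r(Z^c)=r(Z)=c(L')$. Hence $Z^c$ is $(\rho,\gamma/K_3)$-tame. By Lemma \ref{lem:cut}(3), Proposition \ref{prop:hexagon} and \eqref{eq:tame},
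\begin{align*}
\Norm{X}_{E_t}&\les\Norm{Y}_{E_t}+\sqrt{K_1}\Norm{Y'}_{E_t}+\sqrt{K_1K_2}\big(\Norm{Z^c}_{E_t}+\Norm{Z^r}_{E_t}\big)+C(K_3)\\
&\les\big(K_1^{-\delta}+\sqrt{K_1}\,K_2^{-\delta}+\sqrt{K_1K_2}\,K_3^{-\delta}\big)\,\mathcal K\,\Theta(\rho\gamma)+C(K_3).
\end{align*}
Choose $K_1$, then $K_2$, then $K_3$ large enough, depending only on $q$ and $\delta$. We obtain $\mathcal K\le\mathcal K/2+C(q,\delta)$.

So if $r(X),c(X)\le1$ and $\Norm{X}_2\le1$, then $\Norm{X}_{E_t}\les t^{8\delta}$ for all $t\ge1$. Taking $t=1/u$ gives $\mu_{2u}(X)\les u^{-1/p-8\delta}$ for $u\le1$. Since $\delta$ is arbitrary, $\Norm{X}_s\les1$ for $2\le s<p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:incidence}]
We know that $RT(4)$ holds, and $q\mapsto p(q)-q$ is continuous and positive on $[4,6)$. By Proposition \ref{prop:improve}, $RT(q)$ holds for all $q\in[2,6)$.

Now let $2<p<q<6$; the case $p=2$ is trivial. For a random matrix $f$, let $\Phi_0(f)$ be the incidence matrix with blocks $\Eb(\e_{\ell v}f_{\ell v})$, $v\in\ell$. By Bessel's inequality, $r(\Phi_0f)$ and $c(\Phi_0f)$ are at most $\Norm{f}_\infty^2$, and $\Norm{\Phi_0f}_2\le\Norm{f}_2$. So $RT(q)$ gives
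$$\Norm{\Phi_0f}_q\les\Norm{f}_\infty^{1-2/q}\Norm{f}_2^{2/q},$$
which means that $\Phi_0$ maps $L_{q,1}$ to $L_q$. By real interpolation with $L_2$, $\Phi_0$ is bounded on $L_p$. Since $X=\Phi_0((\e_{\ell v}x_{\ell v}))$, the Khintchine inequality of \cite{Lus86} gives
$$\Norm{X}_p^2\les\Norm{r(X)}_{p/2}+\Norm{c(X)}_{p/2}.$$
The converse holds because taking the diagonal part is a contraction on $L_{p/2}$.
\end{proof}

\section{Application to noncommutative Khintchine inequalities}\label{sec:applications}

\begin{proof}[Proof of Theorem \ref{thm:parabola}]
We may assume that $\tau$ is finite and that the $x_n$ are bounded. The lower bound holds because $S_c(x)^2$ and $S_r(x)^2$ are the means of $|Gx|^2$ and $|(Gx)^*|^2$.

For the upper bound, let $\Gamma=\{(m,k)\in\Zb^2:m\equiv k\bmod2\}$. This subgroup contains the parabola. The maps
$$(y,\eta)\mapsto(y,y^2+2\eta)\qquad\text{and}\qquad(w,\omega)\mapsto(-w,-w^2-2\omega)$$
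identify both the lines and the points with $\Gamma$. The difference of the two images is $(y+w,\,y^2+w^2+2(\eta+\omega))$. It lies on the parabola exactly when $\eta+\omega=yw$.

So for every finite $F\subset\Gamma$, the Toeplitz matrix $X_F=(\widehat{Gx}(\alpha-\alpha'))_{\alpha,\alpha'\in F}$ is an incidence matrix. The blocks of $r(X_F)$ and $c(X_F)$ are at most $S_r(x)^2$ and $S_c(x)^2$. By Theorem \ref{thm:incidence},
$$|F|^{-1}\Norm{X_F}_p^p\les\Norm{S_r(x)}_p^p+\Norm{S_c(x)}_p^p.$$
Along a F\o lner sequence, the $X_F$ are uniformly bounded and $|F|^{-1}\tau(|X_F|^{2k})\to\Norm{Gx}_{2k}^{2k}$ for all integers $k\ge1$. By polynomial approximation, the left side tends to $\Norm{Gx}_p^p$.
\end{proof}

For symmetric spaces, let $D_uf=f(\cdot/u)$ and let $\alpha_E=\sup_{u<1}\log\Norm{D_u}_{E\to E}/\log u$ be the lower Boyd index. Recall that $E$ is \emph{left-$2$-monotone} if $\Norm{g}_E\les\Norm{f}_E$ whenever $\int_0^u\mu(g)^2\le\int_0^u\mu(f)^2$ for all $u$. With $E$ and $\M$ as in Theorem \ref{thm:symmetric}, we need three results of \cite{Cad21}.
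\begin{itemize}
\item[C1.] For an orthonormal sequence of unitaries, $Kh_\cap(E,\M)$ implies that $E$ is left-$2$-monotone. Conversely, left-$2$-monotonicity implies the lower bound on $\Norm{Gx}_E$ in $Kh_\cap(E,\M)$.
\item[C2.] If $E$ is left-$2$-monotone and $\max(2,1/\alpha_E)<q<\infty$, then $E$ is an interpolation space for $(L_2,L_q)$.
\item[C3.] Every interpolation space for $(L_2,L_q)$, $2<q<\infty$, is left-$2$-monotone and satisfies $Kh_\cap(E,\M)$ for Rademacher variables.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:symmetric}]
$(ii)\Rightarrow(i)$. By Theorem \ref{thm:parabola} and Bessel's inequality, the map $f\mapsto\sum\Eb(\e_nf)\otimes\xi_n$ is bounded on $L_2$ and on $L_q$. It therefore increases the $K$-functional of this couple by at most a constant factor. The $K$-functional of an operator is equivalent to that of its singular value function, and $(L_2,L_q)$ is a Calder\'on couple \cite{Spa78}. So $\Norm{Gx}_E\les\Norm{\sum\e_nx_n}_E$, and C3 and C1 conclude.

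$(i)\Rightarrow(ii)$. By C1 and C2, it is enough to prove that $\alpha_E>1/6$. Let $\varphi_N=N^{-1/2}\sum_{n=1}^N\xi_n$. Apply $(i)$ to constant sequences and use the Fatou property. This gives $\Norm{f\otimes\varphi_N}_E\les\Norm{f}_E$ for all $f\in E$, uniformly in $N$. Iterating,
$$\Norm{f\otimes\varphi_N\otimes\varphi_N}_E\les\Norm{f}_E.$$

We use the major arc estimate of \cite{Bou93}. Let $N$ be a power of $8$, let $Q\le N^{1/3}$ be a power of $2$, and let $m\in[Q,2Q)$ be odd. If $i$ is prime to $m$, $|t-i/m|\le c/N^2$ and $|x-j/m|\le c/N$ for some $j$, then $|\varphi_N(x,t)|\gtrsim\sqrt{N/Q}$. Here $c>0$ is an absolute constant. These boxes are disjoint, and for each $Q$ their total measure is $\gtrsim(Q/N)^3$.

Take products of boxes with $Q_1Q_2=N^{1/3}$. We find that $|\varphi_N\otimes\varphi_N|\gtrsim N^{5/6}$ on a set of measure $u\approx N^{-5}\log N$. Hence
$$\Norm{D_u}_{E\to E}\les N^{-5/6}\les u^{1/6}(\log N)^{-1/6}.$$
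For $N$ large, $\Norm{D_u}_{E\to E}<u^{1/6}$, and so $\alpha_E>1/6$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:integers}]
Place a copy of $\{(n,n^2):1\le n\le k\}$ in the $k$-th summand of $\bigoplus_k\Zb^2$, and let $\Lambda_0$ be the union of these copies. A polynomial with spectrum in $\Lambda_0$ is a sum of independent centred variables $f_k$. The noncommutative Rosenthal inequality \cite{JX03} gives
$$\Big\|\sum f_k\Big\|_p\les\Norm{S_c(x)}_p+\Norm{S_r(x)}_p+\Big(\sum\Norm{f_k}_p^p\Big)^{1/p}.$$
For $2<p<6$, Theorem \ref{thm:parabola} bounds the last term by the first two, because $\sum\tau(a_k^{p/2})\le\tau((\sum a_k)^{p/2})$ for $a_k\ge0$. So $\Lambda_0$ is $\Lambda(p)_{cb}$. It is not $\Lambda(6)$, by \cite{Bou93}.

We pass to $\Zb$ by the classical transference of \cite{Mey68}. Let $g(\phi,\phi')$ be a Banach-valued trigonometric polynomial of degree at most $d$ in $\phi$. If $h$ is uniform in $[0,1/m]$, then $g(\phi+h,m\phi)$ has the same distribution as $g$. So by Bernstein's inequality, the $L_p$-norms of $g(\phi,m\phi)$ and $g$ differ by at most $2\pi dm^{-1}\Norm{g}_p$.

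Replace the variables one at a time by $m_1\phi,m_2\phi,\dots$, where $(m_j)$ increases fast enough. This maps $\Lambda_0$ injectively into $\Zb$ and changes all vector-valued $L_p$-norms by a factor at most $2$. The image has the required properties.
\end{proof}

\begin{remark}
Theorem \ref{thm:incidence} fails for $p=6$, since the proof of Theorem \ref{thm:parabola} would otherwise show that the parabola is $\Lambda(6)$. Our argument uses the $2$-adic valuation in Sections \ref{sec:bilinear} and \ref{sec:hexagons}. We do not know whether the theorem holds for arbitrary real points and lines.
\end{remark}

\end{document}
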